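\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\eps}{\varepsilon}

\title{Hard spheres have a giant component\\ at every density below close packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Equal hard spheres are placed in a convex vessel or a torus of linear size $L$, in any dimension $d\ge2$. We prove that, at every density below close packing, one connected component of the configuration space carries all of the Gibbs measure except at most $\exp(-cL\log L)$. Reflecting Brownian spheres and the local Metropolis algorithm therefore sample the Gibbs measure up to this error. The order of the exponent is sharp in a disc. We also disprove the conjecture that the configuration space on a large square torus is connected at every such density.
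\end{abstract}

\noindent\emph{AMS subject classifications.} 60K35, 82B21, 52C17, 60J65.

\noindent\emph{Key words.} Hard spheres, configuration space, ergodicity, reflecting Brownian motion, Metropolis algorithm, sphere packing.

\section{Introduction}

Take $N$ spheres of diameter one in a closed vessel of linear size $L$, and let them move continuously without overlapping. Whatever the rule of motion, the system never leaves the connected component of the configuration space in which it started. The Gibbs measure, however, is spread over all components. We ask whether this discrepancy matters when $N$ is proportional to the volume. The interesting case is a dense system, in which almost every sphere is caged by its neighbors.

Our first result is that a single ``giant'' component has Gibbs probability at least $1-\exp(-cL\log L)$. This holds in every dimension $d\ge2$ and at every density below that of the densest packing. The density may even approach close packing at a small polynomial rate in $L$, and a weak gravitational field is allowed. We need no knowledge of the densest packings or of the phase diagram.

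The second result concerns dynamics. Reflecting Brownian spheres started in the giant component have the Gibbs measure as their stationary distribution, up to the same error. The Metropolis algorithm converges to it with the same accuracy, however small the steps. The usual lattice initial conditions belong to the giant component.

The third result is that the exceptional set is real. For discs in a round vessel its probability can be as large as $\exp(-CL\log L)$, at any fixed density. On the square torus it is nonempty for arbitrarily large systems, at a dense set of area fractions between $0.82$ and $0.84$.

The proofs rest on a deterministic fact, Theorem \ref{th:margin}, which may be useful elsewhere. Any two packings of $N$ labeled spheres in a large convex vessel can be moved into each other once the wall is pushed back by a constant distance.

The question goes back to Metropolis et al.\ \cite{MRRTT}, who took the ergodicity of their algorithm for granted. Diaconis \cite{D} drew attention to how little is known about these spaces. Diaconis, Lebeau and Michel \cite{DLM} proved connectivity in a box for $N\le cL$, that is, at densities tending to zero. Kahle \cite{K}, building on \cite{Bo}, showed that $CL$ discs can block all small single-disc moves. Baryshnikov, Bubenik and Kahle \cite{BBK} asked whether connectivity can persist at positive density. H\"ollmer, Noirault, Li, Maggs and Krauth (\cite{HNLMK}, Section 2.2.3) conjectured that on the square torus, after the locally jammed packings are removed, the space is connected for large $N$ at every density below close packing. We show that this conjecture is false as stated (Theorem \ref{th:torus}) and true outside a set of negligible probability (Theorem \ref{th:giant}). As far as we know, a component of probability tending to one had not been established in the literature at any positive density. Rapid mixing results such as \cite{HM} concern low densities and let a disc jump anywhere in the vessel. We give no rates of convergence, and we do not decide whether the exceptional set is empty for a cube at low density.

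Our starting point is the ``Brownian liquid'' of Burdzy, Chen and Pal \cite{BCP}. They find the stationary distribution of reflected Brownian motion with drift in an arbitrary connected open set, and then rule out configurations by rearranging spheres into an optimal packing. Their vessel is open at the top, and they connect its configuration space by lifting and dilating. We use the rearrangement to show that a typical configuration in a closed vessel can make its own free space, and we show that a layer of constant width is enough.

Section \ref{sec:conf} introduces the model and treats the geometry of the configuration space. Section \ref{sec:stat} contains two estimates for the stationary distribution. The results described above are stated and proved in Section \ref{sec:main}.

\section{Configuration space in a closed vessel}\label{sec:conf}

Fix $d\ge2$ and $b\ge1$. We write $B(x,r)$ for an open ball and $|\cdot|$ for length, volume or cardinality. The \emph{vessel} $D$ is the set available to the centers of the spheres. It is either
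\begin{itemize}
\item an open convex set with $B(0,L)\subset D\subset B(0,bL)$, or
\item the torus $\R^d/2L\Z^d$, in which case we take $b=\sqrt d$.
\end{itemize}
Unless stated otherwise, the positive constants $c,C$ and the meaning of ``large $L$'' depend only on $d$ and $b$.

A \emph{packing} is a set of points with mutual distances greater than $1$. Let
\[
\bD_n=\{(x^1,\dots,x^n)\in D^n:\ |x^p-x^q|>1\text{ for }p\ne q\},\qquad \bD=\bD_N .
\]
The configuration space $\bD$ is open, so its components are pathwise connected.

For convex $D$ put $D_h=(1-h/L)D$. By convexity, for $t>0$,
\begin{equation}\label{eq:layers}
D_h+\overline{B(0,t)}\subset D_{h-t},\qquad \overline{D_h}+B(0,t)\subset D_{h-t}.
\end{equation}

\begin{theorem}\label{th:margin}
There is $H=H(d,b)\ge10$ with the following property. If $D$ is convex and $L$ is large then, for every $N$, all configurations whose centers lie in $D_H$ belong to the same component of $\bD$.
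\end{theorem}

The layer along the wall will serve as a parking lot. It has room for only about $HL^{d-1}$ spheres, so the order of the moves matters.

\begin{proof}
Let
\[
S=3\Z^d\cap(D_2\setminus D_{H-8}),\qquad V=D\setminus\overline{D_{H-5}}.
\]
The shell $V$ is connected because $d\ge2$. By (\ref{eq:layers}), the closed unit balls centered in $S$ lie in $D\setminus\overline{D_{H-6}}\subset V$. They are pairwise disjoint.

A slab $\{y: k\le y_1<k+1\}$ contains at most $K=CL^{d-1}$ points of any packing in $D$. Every point of $D_{2+3\sqrt d}\setminus D_{H-8-3\sqrt d}$ has its nearest points of $3\Z^d$ in $S$. Comparing volumes gives $|S|\ge c(H-C)L^{d-1}$ for $L\ge2H$, with $c,C$ independent of $H$. We fix $H\ge10$ so that
\begin{equation}\label{eq:lot}
|S|>3K.
\end{equation}

\emph{Step 1.} Let $\xi\subset D_H$ be a packing, and consider a configuration with all centers in $\xi\cup S$. We claim that any one sphere can be carried to any vacant point of $\xi\cup S$, with the other spheres ending where they began.

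Remove from $V$ the closed unit balls around those other spheres that are in $S$, and call the remaining set $V'$. It is connected, since a path can be diverted around each removed ball. The chosen sphere can move freely in $V'$, and $V'$ contains every point of $S$ not occupied by the others. Motions are reversible, so it suffices to bring the sphere into $V'$ from a point $x\in\xi$ not occupied by the others.

Translate the other centers $y\in\xi$ by $te_1$ if $y_1\ge x_1$ and by $-te_1$ if $y_1<x_1$, for $0\le t\le2$. No distance among these centers, or between them and $x$, decreases. They stay in $D_{H-2}$, at distance greater than $1$ from $V$. At the end they are at distance at least $2$ from the hyperplane $\{y_1=x_1\}$. Now slide the chosen sphere from $x$ in the direction $e_2$ until it reaches $\partial D_{H-6}\subset V'$. Then undo the translations. This proves the claim.

If $|\xi|+|S|>N$ then there is always a vacant point, and we can put the spheres on prescribed points one after another. In this case all configurations with centers in $\xi\cup S$ lie in one component.

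\emph{Step 2.} Let $\omega,\omega'\subset D_H$ be the sets of centers of two configurations. List the slabs $\{k\le y_1<k+1\}$, $k\in\Z$, that meet $D$ in their natural order, as $\Sigma_1,\dots,\Sigma_q$. The numbers $|\omega'\cap\Sigma_k|-|\omega\cap\Sigma_k|$ sum to zero. As in the cycle lemma \cite{DM}, read them cyclically, starting just after an index where the partial sum is smallest. Then all partial sums are nonnegative. Thus, if $A_j$ is the union of the first $j$ slabs in this cyclic order,
\[
|\omega'\cap A_j|+|\omega\setminus A_j|\ge N,\qquad 0\le j\le q.
\]
Let $A_j^+$ consist of $A_j$ and the slabs in the list adjacent to it. At most two slabs are added. The set
\[
\xi_j=(\omega'\cap A_j)\cup(\omega\setminus A_j^+)
\]
is a packing in $D_H$, with $\xi_0=\omega$ and $\xi_q=\omega'$. Moreover,
\[
|\xi_j\cap\xi_{j+1}|\ge|\omega'\cap A_j|+|\omega\setminus A_{j+1}^+|\ge N-3K>N-|S|,
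\]
by (\ref{eq:lot}). By Step 1, the configurations with centers in $\xi_j\cup S$ lie in one component. This component does not depend on $j$, because some configuration has its centers in $(\xi_j\cap\xi_{j+1})\cup S$.
\end{proof}

\begin{definition}
For convex $D$, let $\bG$ be the component given by Theorem \ref{th:margin}. For the torus, represented by $[-L,L)^d$, apply the theorem to the cube $(-L+1,L-1)^d$. It shows that all configurations with centers in $(-L+1+H,L-1-H)^d$ lie in one component of $\bD$, which we call $\bG$. In either case we put $\bG=\varnothing$ if there are no such configurations.
\end{definition}

Note that $\bG$ is invariant under permutations of the labels. We next show that only a long and nearly tight chain of spheres can keep a configuration out of $\bG$.

The \emph{gap} between distinct centers $x,y$ is $|x-y|-1$. A \emph{chain} is a finite sequence of centers in which consecutive terms are distinct, and its \emph{slack} is the sum of the gaps between consecutive terms. On the torus, chains are taken in the periodic lift of the configuration to $\R^d$. Put
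\[
T=4H,\qquad \ell=\frac{L}{2\sqrt d},\qquad \kappa=\frac TL.
\]

\begin{lemma}\label{lem:loose}
For large $L$, a configuration belongs to $\bG$ if either
\begin{itemize}
\item[(i)] all its gaps are greater than $\kappa$, or
\item[(ii)] the endpoints of every chain with slack at most $T$ are within distance $\ell$ of each other.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Multiply all centers by a factor $s$ decreasing from $1$ to $1/(1+\kappa)$. In a convex vessel this is a path in $\bD$ that ends with all centers in $D_H$. On the torus use representatives in $[-L,L)^d$. If $|r|<2L$ and $k\in\Z$ then $|sr+2Lk|\ge s|r+2Lk|$, so each distance on the torus is at least $s$ times its original value. The path ends in the required cube, because $L/(1+\kappa)\le L-2H<L-1-H$.

(ii) Let $\tau(x,y)$ be the infimum of the slacks of chains from $x$ to $y$, with $\tau(x,x)=0$. It is symmetric and satisfies the triangle inequality. With $A=2\ell/T$, we claim that
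\begin{equation}\label{eq:metric}
|x-y|\le\ell+A\,\tau(x,y).
\end{equation}
Follow a chain of slack $\sigma$ from $x$ to $y$. Mark the first step at which the accumulated slack exceeds $T$, restart the count after that step, and continue. There are $r\le\sigma/T$ marked steps, of total length at most $r+\sigma$. They separate $r+1$ pieces, each of slack at most $T$. Hence
\[
|x-y|\le(r+1)\ell+r+\sigma\le\ell+\sigma(\ell+1+T)/T\le\ell+A\sigma,
\]
which proves (\ref{eq:metric}).

For each center $x$ define $w(x)\in\R^d$ by McShane's formula \cite{Mc},
\[
w_i(x)=\inf_y\,\bigl(y_i+A\,\tau(x,y)\bigr),\qquad i=1,\dots,d,
\]
where $y$ runs over the centers. By (\ref{eq:metric}), $x_i-\ell\le w_i(x)\le x_i$, so $|x-w(x)|\le L/2$. If $x$ and $y$ have gap $g$ then $|w(x)-w(y)|\le A\sqrt d\,g=g/\kappa$. Let $x(t)=x+t(x-w(x))$. For $0<t\le\kappa$,
\begin{equation}\label{eq:spread}
|x(t)-y(t)|\ge(1+t)(1+g)-g>1+t.
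\end{equation}

On the torus, $x-w(x)$ is periodic, so this motion is a path in $\bD$. Its endpoint satisfies (i). In a convex vessel use the motion $x(t)/(1+t)$. There are no overlaps, by (\ref{eq:spread}). Since $x-w(x)\in\frac12\overline D$,
\[
\frac{x(t)}{1+t}\in\frac{1+t/2}{1+t}\,D\subset D .
\]
At $t=\kappa$ the factor is at most $1-\kappa/4=1-H/L$, so all centers end in $D_H$.
\end{proof}

\section{Stationary distribution and small gaps}\label{sec:stat}

Each sphere is subject to a drift $v\in\R^d$, with $v=0$ on the torus. Put $f(x)=\exp(2v\cdot x)$, and let $W$ be the measure with density $\prod_p f(x^p)$ on each $\bD_n$. Let $I_n=W(\bD_n)$ and $I_0=1$. The \emph{Gibbs measure} on $\bD$ is $\mu=W/I_N$. For $v=0$ it is the uniform distribution.

Let $\rho_*$ be the supremum, over all packings $\omega\subset\R^d$, of
\[
\limsup_{r\to\infty}\,(2r)^{-d}\,|\omega\cap[-r,r]^d| .
\]
This is the number density of close packing. Averaging over translations shows that an open cube of side $s$ contains a packing with at least $\rho_*s^d$ points. We assume throughout this section that
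\begin{equation}\label{eq:hyp}
N\le(\rho_*-L^{-a})|D|,\qquad |v|\le L^{a-1},\qquad\text{where } a=\frac1{8d(d+2)^2}.
\end{equation}
We have not tried to optimize $a$. Note that $e^{-2bL^a}\le f\le e^{2bL^a}$ on $D$. Put
\[
R=L^{1/(4d(d+2))},\qquad \Lambda=e^{\sqrt R}=\exp\bigl(L^{(d+2)a}\bigr).
\]

The first lemma bounds the cost of adding a sphere. It is proved by rearranging spheres into an optimal packing, as in \cite{BCP}, Theorem 5.3. Related local modifications appear in \cite{Ma}.

\begin{lemma}\label{lem:insert}
For large $L$ and $0\le n<N$ we have $I_n\le\Lambda I_{n+1}$. In particular, $I_N>0$.
\end{lemma}

\begin{proof}
Let $s=8d\rho_*L^a$ and $M=\lceil\rho_*(s-4)^d\rceil$. Consider the half-open cubes of a grid of mesh $s$ that are contained in $D$, or in $[-L,L)^d$ for the torus. Their number $q$ is at least $(1-Cs/L)|D|s^{-d}$. Hence
\[
qM\ge\bigl(\rho_*-\tfrac12L^{-a}-CL^{a-1}\bigr)|D|\ge N .
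\]
So every configuration in $\bD_n$ has a cube $Q$ containing $m<M$ centers.

Fix $Q$ and the set of labels of these $m$ centers. There are at most $q(N+1)^M\le\exp(CML^a)$ choices. Let $W'$ be the weight of all configurations of $n-m$ spheres with centers in $D\setminus Q$. The configurations corresponding to our choice have weight at most
\[
\Bigl(\int_Qf\Bigr)^mW'\le\exp(CML^a)\,W'.
\]

Take a packing of $M$ points in the concentric cube of side $s-4$, and dilate it about the center of $Q$ by the factor $1+1/s$. The new points are more than $1+1/s$ apart and at distance at least $3/2$ from the complement of $Q$. Choose $m+1$ of them, and put one center anywhere within $1/(2s)$ of each. This is compatible with every configuration in $D\setminus Q$. Therefore $I_{n+1}\ge\exp(-CML^a)W'$. Summing over the choices gives $I_n\le\exp(CML^a)I_{n+1}$. Finally, $CML^a\le CL^{(d+1)a}\le\log\Lambda$ for large $L$.
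\end{proof}

\begin{remark}\label{rem:fixed}
Suppose that $v=0$ and $N\le\rho|D|$ for a fixed $\rho<\rho_*$. Then the proof works with a constant $s$, and gives $I_n\le L^CI_{n+1}$ with $C$ depending also on $\rho$.
\end{remark}

The second lemma says that a thin region is unlikely to contain many very small gaps. To prove it we cut the region loose by discarding a few spheres, dilate it, and count the volume gained.

\begin{lemma}\label{lem:tight}
Let $\theta>0$. Let $z_1,\dots,z_n\in D$ have mutual distances at least $10dR$, where $n\le L/R$. Let $E$ be the event that at least $\theta L$ centers in $\bigcup_iB(z_i,R)$ have a gap of at most $L^{-1/2}$ to some other center. Then $\mu(E)\le\exp(-cL\log L)$ for large $L$. Here the constants may depend on $\theta$.
\end{lemma}

\begin{proof}
Put $U(t)=\bigcup_iB(z_i,t)$. The balls forming $U(3dR)$ are at distance at least $R$ from each other, and every packing has at most $CLR^{d-1}$ points in $U(3dR)$. For $0\le j\le2d$ let
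\[
\eta_j=R^{(d+1)j}L^{-1/2},\qquad\text{so that }\eta_j\le R^{-2d}.
\]
Call a center \emph{$j$-tight} if it has a gap of at most $\eta_j$ to another center. Let $M_j$ be the number of $j$-tight centers in $U((j+1)R)$. This number is nondecreasing in $j$.

\emph{Step 1: choosing a cut.} Consider a configuration in $E$. Then $M_0\ge\theta L$, so $M_{2d}\le CLR^{d-1}<R^dM_0$. It follows that $M_{j+1}\le\sqrt R\,M_j$ for some $j<2d$. Write $\eta=\eta_{j+1}$.

Let $t$ run over the multiples of $\eta$ in $[(j+1)R+2,\,(j+2)R-2]$. There are at least $R/(2\eta)$ and at most $L$ of them. For a given $t$, discard all centers in $U(t+\eta)\setminus U(t)$ and all $(j+1)$-tight centers in $U(t+2)\setminus U(t)$. A center lies in the first shell for at most one $t$, and in the second for at most $3/\eta$ values of $t$. So for some $t$ the number $k$ of discarded centers satisfies
\[
k\le\frac{2\eta}R\Bigl(CLR^{d-1}+\frac{3M_{j+1}}\eta\Bigr)\le\frac{7M_j}{\sqrt R}.
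\]

Take a maximal family of disjoint pairs of centers in $U(t)$ with gaps at most $\eta_j$, and let $m$ be its size. Each center counted by $M_j$ is within distance $2$ of a member of one of these pairs. A closed ball of radius $2$ holds at most $5^d$ centers. Hence $m\ge M_j/(2\cdot5^d)$, and
\begin{equation}\label{eq:km}
m\ge cL,\qquad k\le Cm/\sqrt R .
\end{equation}
The remaining $N-k$ centers have the following properties.
\begin{itemize}
\item[(a)] None lies in $U(t+\eta)\setminus U(t)$.
\item[(b)] Every gap between a center in $U(t)$ and a center outside $U(t)$ exceeds $\eta$.
\item[(c)] There are $m$ disjoint pairs in $U(t)$ with gaps at most $\eta_j$.
\end{itemize}
Let $F=F(j,t,k,m)\subset\bD_{N-k}$ be the set defined by (a)--(c). We choose the labels of the discarded spheres and integrate over their positions. Since $N\int_Df\le\Lambda$, this gives
\begin{equation}\label{eq:sum}
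W(E)\le\sum_{j,t,k,m}\Lambda^k\,W(F(j,t,k,m)),
\end{equation}
where $k$ and $m$ are subject to (\ref{eq:km}).

\emph{Step 2: dilating.} We will show that
\begin{equation}\label{eq:gain}
W(F)\le(C/R)^m\,I_{N-k}.
\end{equation}
Let $\delta=\eta/(12bdR)$. Put $\gamma=7dR\delta/L\le\delta$ for a convex vessel, and $\gamma=0$ for the torus. Define
\[
\Phi(x)=\begin{cases}x+\delta(x-z_i)-\gamma z_i,& x\in B(z_i,t),\\ x,& x\notin U(t+\eta).\end{cases}
\]
If $x\in D\cap B(z_i,t)$ and $|u|<\delta/2$ then
\begin{equation}\label{eq:move}
|\Phi(x)+u-x|<3dR\delta+7bdR\delta+\delta/2<\eta .
\end{equation}
Also $\Phi(x)+u\in D$. Indeed, in the convex case
\[
\Phi(x)+u=(1-\gamma)x+\bigl[(\gamma+\delta)(x-z_i)+u\bigr],
\]
and the vector in brackets is shorter than $7dR\delta=\gamma L$, so it lies in $\gamma D$. By (\ref{eq:move}), $\Phi$ maps $B(z_i,t)$ into $B(z_i,t+\eta)$. Hence $\Phi$ is injective on its domain. Its Jacobian is at least $1$.

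Let $\Pi$ be a set of $m$ disjoint pairs of labels $(p,q)$ with $p<q$. Let $F_\Pi$ be the part of $F$ on which these pairs satisfy (c). For each second label $q$, choose $u_q$ uniformly in $B(0,\delta/2)$, independently. Put $u_p=0$ for all other labels. By (a), we may define on $F_\Pi$ the map
\[
\Psi_u\bigl((x^p)_p\bigr)=\bigl(\Phi(x^p)+u_p\bigr)_p .
\]
It takes values in $\bD_{N-k}$. Two centers in the same ball $B(z_i,t)$ end at distance greater than $(1+\delta)-\delta=1$. A center in $U(t)$ and one outside do not collide, by (b) and (\ref{eq:move}).

The map $\Psi_u$ is injective and has Jacobian at least $1$. It changes the density of $W$ by a factor of at most $\exp(C|v|\eta LR^{d-1})\le2$. So $W(F_\Pi)\le2W(\Psi_uF_\Pi)$. Averaging over $u$,
\begin{equation}\label{eq:average}
W(F_\Pi)\le2\int_{\bD_{N-k}}\mathbb P(\mathbf y\in\Psi_uF_\Pi)\,W(d\mathbf y).
\end{equation}

If $\mathbf y\in\Psi_uF_\Pi$ then, for every $(p,q)\in\Pi$,
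\[
1+\delta<|y^q-y^p-u_q|\le(1+\delta)(1+\eta_j).
\]
For fixed $\mathbf y$, this confines $u_q$ to a spherical shell of thickness at most $2\eta_j$. The shell meets $B(0,\delta/2)$ in volume at most $C\eta_j\delta^{d-1}$. So the probability in (\ref{eq:average}) is at most $(C\eta_j/\delta)^m\le(CR^{-d})^m$.

That probability is zero unless, for every $(p,q)\in\Pi$, the points $y^p,y^q$ lie in $U(3dR)$ and within distance $2$ of each other. A given $\mathbf y$ has at most $CLR^{d-1}$ such pairs. Since $m\ge cL$, the number of sets $\Pi$ that contribute is at most $(CLR^{d-1})^m/m!\le(CR^{d-1})^m$. Summing (\ref{eq:average}) over $\Pi$ proves (\ref{eq:gain}).

\emph{Step 3: summing.} By Lemma \ref{lem:insert}, $I_{N-k}\le\Lambda^kI_N$. By (\ref{eq:km}), $k\le m$ and $\Lambda^{2k}\le e^{Cm}$. Now (\ref{eq:sum}) and (\ref{eq:gain}) give
\[
\mu(E)\le2dL\sum_{m\ge cL}(m+1)(C/R)^m\le\exp(-c'L\log L).\qedhere
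\]
\end{proof}

\section{The giant component and its exceptions}\label{sec:main}

\subsection{Size of the giant component}

\begin{theorem}\label{th:giant}
Let $d\ge2$, and let $D$ be a convex vessel or a torus as in Section \ref{sec:conf}. There are $c>0$ and $L_0<\infty$, depending only on $d$ and $b$, such that if $L\ge L_0$ and (\ref{eq:hyp}) holds then
\[
\mu(\bG)\ge1-\exp(-cL\log L).
\]
\end{theorem}

Condition (\ref{eq:hyp}) covers the uniform distribution at every fixed density $\rho<\rho_*$. In particular, two independent uniform configurations can be moved into each other, labels included, with probability tending to one.

\begin{proof}[Proof of Theorem \ref{th:giant}]
Fix a set $Z\subset D$ of at most $CL^d$ points such that every point of $D$ is within distance $1$ of $Z$.

Consider a configuration outside $\bG$. By Lemma \ref{lem:loose}(ii), it has a chain of slack at most $T$ whose endpoints are more than $\ell$ apart. Erase its loops, and stop it when it first gets farther than $\ell$ from its starting point $y$. Its steps have length at most $T+1$. So it lies in $B(y,L/2)$, and on the torus the projection preserves distances between its points.

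Let $n=\lfloor\ell/(11dR)\rfloor$. For $1\le i\le n$, take the first point of the chain at distance at least $11dR(i-1)$ from $y$, and choose $z_i\in Z$ within distance $1$ of it. The points $z_i$ are at least $11dR-T-3\ge10dR$ apart.

The chain ends outside every ball $B(z_i,R)$, so it has at least $(R-1)/(T+1)$ points in each of them. Altogether these are at least $2\theta L$ points, for some $\theta=\theta(d,b)>0$. Each of them begins a step of the chain, and at most $T\sqrt L$ steps have a gap greater than $L^{-1/2}$. Hence, for large $L$, the event of Lemma \ref{lem:tight} occurs for $z_1,\dots,z_n$.

There are at most $|Z|^n\le\exp(CR^{-1}L\log L)$ choices of these points. Since $R\to\infty$, the theorem follows from Lemma \ref{lem:tight} and a union bound.
\end{proof}

\subsection{Brownian spheres and the Metropolis algorithm}

We use Theorem 2.3(i) and (iii) of \cite{BCP}. They state that in any open connected subset of Euclidean space there is a reflected Brownian motion with a given constant drift $\mathbf v$, unique in law. If $\exp(2\mathbf v\cdot\mathbf x)$ is integrable over the set, then its normalization is the density of the unique stationary distribution. For a convex vessel, \emph{Brownian spheres} started in a component of $\bD$ will mean this process in that component, with $\mathbf v=(v,\dots,v)$.

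The \emph{Metropolis chain} with step $h>0$ picks a sphere uniformly and proposes to displace its center $x$ by a vector $u$ uniform in $B(0,h)$. The move is \emph{legal} if the new configuration is in $\bD$. A legal move is accepted with probability $\min(1,f(x+u)/f(x))$, and other moves are rejected.

\begin{theorem}\label{th:dyn}
Make the assumptions of Theorem \ref{th:giant}. Suppose that the initial configuration is in $\bG$, as is the case if all its gaps exceed $T/L$.
\begin{itemize}
\item[(i)] If $D$ is convex, the stationary distribution of the Brownian spheres is within $\exp(-cL\log L)$ of $\mu$ in total variation.
\item[(ii)] For every $h>0$, the law of the Metropolis chain converges in total variation to a limit within $\exp(-cL\log L)$ of $\mu$.
\end{itemize}
\end{theorem}

Thus caging may slow these dynamics down, but below close packing it has a negligible effect on their equilibrium.

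\begin{proof}[Proof of Theorem \ref{th:dyn}]
The condition on the gaps is sufficient by Lemma \ref{lem:loose}(i).

(i) The stationary distribution is $\mu(\cdot\mid\bG)$. Its distance from $\mu$ is $1-\mu(\bG)$.

(ii) Call two configurations equivalent if they are joined by finitely many legal moves. The equivalence classes are open, so $\bG$ is contained in one class $\bG'$. On $\bG'$ the chain is reversible with respect to $\mu'=\mu(\cdot\mid\bG')$, and $\mu'$ is within $1-\mu(\bG)$ of $\mu$.

Every point of $\bG'$ has a small product neighborhood $O$ such that the $N$-step and $(N+1)$-step kernels from points of $O$ dominate a positive multiple of Lebesgue measure on $O$. A sequence of legal moves stays legal under small perturbations, so $O$ is reached with positive probability from every point of $\bG'$. Thus the chain is $\mu'$-irreducible and aperiodic. By \cite{T}, Theorem 1, its law converges to $\mu'$ in total variation from almost every starting point.

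To pass to every starting point we check, in the spirit of \cite{RR}, that all spheres eventually move. Suppose that $J$ is the set of spheres that have moved by a given time. On this event their positions have an absolutely continuous law. This is because there are finitely many patterns of choices and acceptances, and for each pattern the displacements are nonempty sums of distinct independent uniform vectors.

Suppose that $J$ omits some sphere. Consider the auxiliary chain that rejects all moves of spheres outside $J$. It has a finite invariant measure equivalent to Lebesgue measure on the allowed positions of the spheres in $J$. By the Poincar\'e recurrence theorem, from almost every starting point it almost surely returns infinitely often to every neighborhood of that point. In a small enough neighborhood, the true chain moves a sphere outside $J$ with probability bounded below. The two chains agree until such a move, so it occurs almost surely.

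Hence all spheres have moved by some finite time, and the law at the first such time is absolutely continuous. Convergence follows from the strong Markov property.
\end{proof}

\subsection{A ring along the wall}

\begin{theorem}\label{th:ring}
Let $d=2$, $v=0$ and $0<\rho<\rho_*$. Let $D=B(0,L)$ and $N=\lfloor\rho|D|\rfloor$. There is $C=C(\rho)$ such that, along a sequence $L\to\infty$,
\[
1-\mu(\bG)\ge\exp(-CL\log L).
\]
\end{theorem}

So the order of the exponent in Theorem \ref{th:giant} cannot be improved in general. The obstruction is the familiar circular arch. That some vessels lose connectivity at vanishing density is noted in \cite{BBK}.

\begin{proof}[Proof of Theorem \ref{th:ring}]
For a large integer $m$ let $\alpha=2\pi/m-m^{-5}$, and define $L$ by $2L\sin(\alpha/2)=1$. Then $m\sim2\pi L$. Put $\eps=1/(4L)$.

Suppose that two centers have norms $L-u$ and $L-u'$, with $0\le u'\le u\le\eps$, and make an angle $\phi\in[0,\pi]$ at the origin. Then
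\[
1<(u-u')^2+4(L-u)(L-u')\sin^2\frac\phi2\le u^2+4L^2\Bigl(1-\frac uL\Bigr)\sin^2\frac\phi2 .
\]
Hence $4L^2\sin^2(\phi/2)>1+u/(2L)$. It follows that $\phi>\alpha$, and that $\phi>\alpha+L^{-3}/20$ if $u=\eps$.

Now $m\alpha+L^{-3}/20>2\pi$ for large $m$. So, if $m$ centers have norms at least $L-\eps$, none has norm exactly $L-\eps$. Let $E$ be the set of configurations whose first $m$ centers have norms greater than $L-\eps$. We have shown that $E$ is both open and closed in $\bD$. It contains no configuration with centers in $D_H$, so it is disjoint from $\bG$.

Let $I'_n$ be the analogue of $I_n$ for the vessel $B(0,L-2)$. Place the first $m$ centers within $m^{-5}$ of the vertices of a regular $m$-gon of circumradius $L-m^{-5}$ about the origin. They do not overlap, because $2L\sin(\pi/m)\ge1+cm^{-4}$. Place the other centers in $B(0,L-2)$. This shows that
\[
W(E)\ge(\pi m^{-10})^m\,I'_{N-m}.
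\]
On the other hand, at most $CL$ centers fit in $D\setminus B(0,L-2)$, so
\[
I_N\le\sum_{j\le CL}(N|D|)^j\,I'_{N-j}.
\]
For $j\le m$ we have $I'_{N-j}\le|D|^{m-j}I'_{N-m}$. For $j>m$, Remark \ref{rem:fixed}, applied with a density between $\rho$ and $\rho_*$, gives $I'_{N-j}\le L^{C(j-m)}I'_{N-m}$. Thus $I_N\le\exp(CL\log L)\,I'_{N-m}$, and the theorem follows.
\end{proof}

\subsection{Traps on the square torus}

\begin{theorem}\label{th:torus}
Let $d=2$ and $\rho_1=4/(2+\sqrt3)$. For every $\rho$ in a dense $G_\delta$ subset of $(\frac{35}{36}\rho_1,\rho_1)$ there are infinitely many $N$ with the following property. On the square torus of area $N/\rho$, the set $\bG$ is nonempty, and some configuration in $\bD$ cannot be moved into $\bG$, even if discs are allowed to touch.
\end{theorem}

These densities lie below $\rho_*=2/\sqrt3$. They correspond to area fractions from about $0.818$ to about $0.842$. No configuration in $\bD$ is locally jammed, and $\bG$ is invariant under relabeling. So the theorem refutes the conjecture of \cite{HNLMK}, for labeled and unlabeled discs alike. The stress argument in the proof is standard in rigidity theory; see \cite{DTSC}.

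\begin{proof}[Proof of Theorem \ref{th:torus}]
Take the snub square tiling $3.3.4.3.4$ with edge length $6$. Its triangles are joined in pairs into rhombi, and rhombi and squares alternate as on a checkerboard. Its periods form a square lattice of mesh $6\sqrt{2+\sqrt3}$, with two rhombi and two squares per cell. The four rhombi that face a given rhombus across its adjacent squares are its translates by the four shortest periods. The edge directions of the two translation classes of rhombi differ by $30^\circ$ modulo $60^\circ$. A shortest period is a sum $e+e'$ of two consecutive edge vectors whose directions differ by $30^\circ$.

Subdivide the tiles into unit triangles and unit squares, and pass to the torus made of $k\times k$ cells. There are $144k^2$ vertices, at mutual distances at least $1$, and their density is $\rho_1$. Delete the central vertex of any number of the $4k^2$ large triangles. This leaves an edge-to-edge tiling by regular triangles, squares and hexagons with unit sides. Its number $N$ of vertices can be any integer in $[140k^2,144k^2]$.

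We claim that if vectors $u_x$, attached to the vertices on the torus, satisfy
\begin{equation}\label{eq:flex}
(u_x-u_y)\cdot(x-y)\ge0\qquad\text{for all edges }xy,
\end{equation}
then they are all equal. Let $\sigma_{xy}>0$ be the distance between the centers of the two tiles that share the edge $xy$. The segment joining these centers is perpendicular to $xy$, and the segments close up around each vertex. So $\sum_y\sigma_{xy}(x-y)=0$ for every $x$. Summing (\ref{eq:flex}) with the weights $\sigma_{xy}$ gives zero, so equality holds on every edge. Therefore $u_x-u_y=\psi_{xy}(x-y)^\perp$ for some numbers $\psi_{xy}$.

Summing around a unit triangle shows that $\psi$ is equal on its three sides. Summing around a unit square shows that $\psi$ is equal on opposite sides. The unit triangles that remain in a large triangle are connected through shared edges. Hence $\psi$ is constant on each rhombus, and its value is carried across the adjacent squares. So $\psi$ takes just two values $\psi_0,\psi_1$, one for each class of rhombi. Going once around the torus gives $k(\psi_0e+\psi_1e')=0$. Thus $\psi_0=\psi_1=0$, which proves the claim.

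Write $\|u\|=\max_x|u_x|$. By compactness there is $\beta>0$, depending on the tiling, such that whenever $\sum_xu_x=0$ some edge has $(u_x-u_y)\cdot(x-y)\le-\beta\|u\|$. Fix $0<\eps<\min(1,\beta/4)$. If $\|u\|=\eps$, the squared length of that edge after the displacement is at most $1-2\beta\eps+4\eps^2\le1-\beta\eps$.

Dilate the torus and the vertices by $1+s$, where $0<s<1$ and $(1+s)^2(1-\beta\eps)<1$. This gives a configuration in $\bD$. Any motion starting from it has the form $(1+s)(x+u_x(t)+z(t))$, with $u$ and $z$ continuous, $u(0)=0$ and $\sum_xu_x(t)=0$. If the discs never overlap then $\|u(t)\|$ never reaches $\eps$. So every point of the torus stays within distance $4$ of a center.

For large $k$, Theorem \ref{th:giant} shows that $\bG\ne\varnothing$. By definition, $\bG$ then contains a configuration with an empty strip of width $2H+2>8$. Hence our configuration cannot be moved into $\bG$.

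As $s$ varies, the density ranges over an open interval with right endpoint $\rho_1N/(144k^2)$. Let $O_k$ be the union of these intervals over $N\in[140k^2,144k^2]$. For each $k_0$, the set $\bigcup_{k\ge k_0}O_k$ meets $(\frac{35}{36}\rho_1,\rho_1)$ in an open dense subset. By Baire's theorem, the densities in this interval that lie in infinitely many $O_k$ form a dense $G_\delta$ set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBK} Baryshnikov, Y., Bubenik, P. and Kahle, M. (2014). Min-type Morse theory for configuration spaces of hard spheres. \emph{Int. Math. Res. Not.} \textbf{2014} 2577--2592.

\bibitem{Bo} B\"or\"oczky, K. (1964). \"Uber stabile Kreis- und Kugelsysteme. \emph{Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.} \textbf{7} 79--82.

\bibitem{BCP} Burdzy, K., Chen, Z.-Q. and Pal, S. (2011). Archimedes' principle for Brownian liquid. \emph{Ann. Appl. Probab.} \textbf{21} 2053--2074.

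\bibitem{D} Diaconis, P. (2009). The Markov chain Monte Carlo revolution. \emph{Bull. Amer. Math. Soc.} \textbf{46} 179--205.

\bibitem{DLM} Diaconis, P., Lebeau, G. and Michel, L. (2011). Geometric analysis for the Metropolis algorithm on Lipschitz domains. \emph{Invent. Math.} \textbf{185} 239--281.

\bibitem{DTSC} Donev, A., Torquato, S., Stillinger, F. H. and Connelly, R. (2004). Jamming in hard sphere and disk packings. \emph{J. Appl. Phys.} \textbf{95} 989--999.

\bibitem{DM} Dvoretzky, A. and Motzkin, T. (1947). A problem of arrangements. \emph{Duke Math. J.} \textbf{14} 305--313.

\bibitem{HM} Hayes, T. P. and Moore, C. (2014). Lower bounds on the critical density in the hard disk model via optimized metrics. arXiv:1407.1930.

\bibitem{HNLMK} H\"ollmer, P., Noirault, N., Li, B., Maggs, A. C. and Krauth, W. (2021). Sparse hard-disk packings and local Markov chains. arXiv:2109.13343.

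\bibitem{K} Kahle, M. (2009). Sparse stable configurations of hard discs in a box. arXiv:0908.1830.

\bibitem{Ma} Magazinov, A. (2018). On percolation of two-dimensional hard disks. \emph{Comm. Math. Phys.} \textbf{364} 1--43.

\bibitem{Mc} McShane, E. J. (1934). Extension of range of functions. \emph{Bull. Amer. Math. Soc.} \textbf{40} 837--842.

\bibitem{MRRTT} Metropolis, N., Rosenbluth, A. W., Rosenbluth, M. N., Teller, A. H. and Teller, E. (1953). Equation of state calculations by fast computing machines. \emph{J. Chem. Phys.} \textbf{21} 1087--1092.

\bibitem{RR} Roberts, G. O. and Rosenthal, J. S. (2006). Harris recurrence of Metropolis-within-Gibbs and trans-dimensional Markov chains. \emph{Ann. Appl. Probab.} \textbf{16} 2123--2139.

\bibitem{T} Tierney, L. (1994). Markov chains for exploring posterior distributions. \emph{Ann. Statist.} \textbf{22} 1701--1762.

\end{thebibliography}
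\end{document}
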